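\documentclass[10pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs,enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\I}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Grow}{\textsc{Grow}}
\newcommand{\Augment}{\textsc{Augment}}
\DeclareMathOperator{\spa}{span}
\setlist[enumerate]{topsep=2pt,itemsep=0pt}
\SetArgSty{textnormal}
\SetKwProg{myproc}{procedure}{}{}
\SetKwFor{ForEach}{for each}{do}{end}
\SetKwFor{RepTimes}{repeat}{times}{end}

\title{A Polynomial-Time Algorithm for the Matroid Intersection Problem\\ with a Common Independence Oracle}
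\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of finding a largest common independent set of two matroids when a query reveals only whether a set is independent in both of them. B\'erczi, Kir\'aly, Yamaguchi, and Yokoi solved this problem when one matroid is a unit-capacity partition matroid or an elementary split matroid, and left the general case open. We settle it by giving a deterministic polynomial-time algorithm for two arbitrary matroids.

The oracle does not determine the exchange graph, so the usual search for an augmenting path is unavailable. Instead, we build representative sets from oracle queries, in a way that resembles that of Huang and Ward. For each of polynomially many guesses we keep only the lightest set consistent with that guess, and we prove that a fixed shortest augmenting path can be assembled from the sets that survive.
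\end{abstract}

\section{Introduction}

Let $M_1=(X,\I_1)$ and $M_2=(X,\I_2)$ be matroids on a ground set of $n$ elements, and call a set \emph{feasible} if it belongs to $\I_1\cap\I_2$. The \textsc{Matroid Intersection} problem asks for a feasible set of maximum size. It contains bipartite matching and the search for an arborescence as special cases, and its solution in polynomial time~\cite{AD71,Edm70,Law75} is one of the basic results of combinatorial optimization.

The problem is defined by the family $\I_1\cap\I_2$ alone. Its classical algorithms need more, since they query each matroid separately. The most direct way to present the family itself is a \emph{common independence oracle}, which answers only whether a given set is feasible. B\'erczi, Kir\'aly, Yamaguchi, and Yokoi~\cite{BKYY23} asked whether the problem remains tractable with this oracle. In other words, is it enough to know that a set system \emph{is} an intersection of two matroids, or must we also be told what the two matroids are?

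Two things are lost in this model. First, when an exchange fails, we do not learn which matroid is responsible, so arcs of the exchange graph have no visible direction. Second, if an element creates a circuit in each matroid and one circuit contains the other, then only the smaller is seen, so some arcs are not visible at all. An augmenting path may consist largely of such hidden arcs.

\subsection{Our Contributions}

We answer the question affirmatively: \emph{a maximum-cardinality common independent set of two arbitrary matroids can be found in deterministic polynomial time using only a common independence oracle} (Theorem~\ref{thm:main}). To our knowledge, only approximation algorithms were previously available for general matroids in this model. Table~\ref{tab:1} compares the result with earlier work. Every oracle model in the table can simulate the common independence oracle, so our theorem implies the tractability of the cardinality problem in all of them.

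\begin{table}[h]
\centering
\begin{tabular}{llll}
\toprule
Oracle & Assumption on one matroid & Guarantee & Source\\
\midrule
Separate independence oracles & none & exact & \cite{AD71,Edm70,Law75}\\
Sum of the two ranks & none & exact & \cite{BKYY23}\\
Minimum of the two ranks & none & exact & \cite{Bar06,BBKOYY24}\\
Common indep.\ and maximum rank & none & exact & \cite{BKYY23}\\
\midrule
Common independence & partition, unit capacities & exact & \cite{BKYY23}\\
Common independence & elementary split & exact & \cite{BKYY23}\\
Common independence & none & $1-\epsilon$, $\epsilon$ fixed & \cite{Cun86,LSV10}\\
Common independence & none & exact & Thm~\ref{thm:main}\\
\bottomrule
\end{tabular}
\caption{Polynomial-time algorithms for maximum-cardinality matroid intersection.}
\label{tab:1}
\end{table}

Our approach resembles the work of Huang and Ward~\cite{HW} on kernels for $\ell$-matchoids. Their algorithm does not try to recognize the elements of an optimal solution. It guesses how that solution obstructs other elements, keeps one element of extreme weight for each guess, and recomputes these representatives whenever new candidates arrive. When an oracle hides the underlying structure, as in their algorithm for coverage functions, they do not reconstruct that structure either. They classify each candidate by comparing it, through the oracle, with a stored \emph{parent}.

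Our scheme works with pieces of an augmenting path in place of single elements. Our guess consists of a stored parent piece, one of its two circuits, and two elements. We cannot tell which matroid the circuit belongs to. However, all pieces that share the circuit must run in the same direction, and this makes it safe to keep only the lightest one. The theorems of~\cite{HW} do not apply directly, because they query the matroids separately and produce exponentially large sets. The new ingredients are two tests that certify reachability in the hidden exchange graph (Section~\ref{sec:tests}), and a decomposition of shortest paths for which two levels of parents suffice (Section~\ref{sec:main}).

Our aim is to settle tractability, and the running time is far from practical: a crude count gives $\cO(n^{44})$ queries. We do not resolve the weighted problem under the common independence oracle.

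\subsection{Related Work}

B\'ar\'asz~\cite{Bar06} solved the cardinality problem given an oracle for the minimum of the two rank functions. That oracle was studied further by B\'ar\'asz et al.~\cite{BBKOYY24}, and the weighted problem under it is the subject of a recent paper by Oki~\cite{Oki26}. Unlike ours, it gives quantitative information about infeasible sets. The idea of querying small exchanges and then working in any graph consistent with the answers appears in~\cite{BBKOYY24}, and we use a simple version of it in Lemma~\ref{lem:cycle}. With the exception of the one for partition matroids, the results of~\cite{BKYY23} in Table~\ref{tab:1} also hold with weights.

Local search with exchanges of size $\cO(1/\epsilon)$ needs only feasibility queries and gives a $(1-\epsilon)$-approximation. This follows from Cunningham's bound on the length of augmenting paths~\cite{Cun86}; see also Lee, Sviridenko, and Vondr\'ak~\cite{LSV10}. For the more general matroid parity problem, an exact solution requires superpolynomially many queries~\cite{JK82,Lov81}. Our result shows that the gap between the two problems persists when both are presented in the same way, by a membership oracle for their feasible sets.

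Representative sets were introduced as an algorithmic tool by Monien~\cite{Mon85}. They were developed for linear matroids by Marx~\cite{Mar09} and Fomin et al.~\cite{FLPS16}, and for matroids given by oracles in~\cite{HW}.

\section{Preliminaries}

We write $A+e$ for $A\cup\{e\}$, $A-e$ for $A\setminus\{e\}$, and $A\sd B$ for symmetric difference. Paths and cycles are directed unless we say otherwise, and we often identify them with their vertex sets.

Throughout, we fix a feasible set $I$ and let $k=|I|$. Our task is to find a feasible set of size $k+1$ if there is one. For $\sigma\in\{1,2\}$, the operator $\spa_\sigma$ and the term \emph{$\sigma$-circuit} refer to the truncation of $M_\sigma$ to rank $k$, whose independent sets are the members of $\I_\sigma$ of size at most $k$.

Let $J$ be a feasible set of size $k$. The \emph{exchange graph} $G_J$ has vertex set $X$. For $x\in J$ and $y\notin J$, it has an arc $x\to y$ of \emph{type 1} if $J-x+y\in\I_1$, and an arc $y\to x$ of \emph{type 2} if $J-x+y\in\I_2$. We put $G=G_I$. An element $y\notin I$ is a \emph{source} if $I+y\in\I_1$ and a \emph{sink} if $I+y\in\I_2$. We use the following standard facts; see~\cite[Chapters 39 and 41]{Sch03}.

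\begin{proposition}\label{prop:basic}
Let $J$ be a feasible set of size $k$, let $B\subseteq X$ have size $k$, and let $\sigma\in\{1,2\}$.
\begin{enumerate}
\item If $B\in\I_\sigma$, then the type-$\sigma$ arcs of $G_J$ contain a perfect matching of $J\sd B$.
\item If these arcs contain exactly one perfect matching of $J\sd B$, then $B\in\I_\sigma$.
\item For $Q\subseteq J$ and $y\notin J$, we have $y\in\spa_\sigma(J\setminus Q)$ if and only if there is no type-$\sigma$ arc between $y$ and $Q$.
\item If $F,F'\in\I_\sigma$, $|F|\le|F'|\le k$, and $F'\subseteq\spa_\sigma(F)$, then $\spa_\sigma(F')=\spa_\sigma(F)$.
\item If a feasible set of size $k+1$ exists, then $G$ has a path from a source to a sink. If $P$ has the fewest vertices among all such paths, then $I\sd P$ is feasible and has size $k+1$.
\end{enumerate}
\end{proposition}

A path $v_0,\dots,v_L$ is \emph{taut} if there is no arc $v_i\to v_j$ with $j>i+1$. Shortest paths are taut. A taut path may have any number of \emph{backward} arcs $v_j\to v_i$ with $j>i$. We say that such an arc \emph{jumps over} the arcs of the path between $v_i$ and $v_j$.

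\begin{lemma}\label{lem:paths}
Let $J$ be a feasible set of size $k$.
\begin{enumerate}
\item No proper subset of a taut path contains a path from its first vertex to its last.
\item If $V$ is the set of ends of some of the type-$\sigma$ arcs of a taut path in $G_J$, then these arcs form the only type-$\sigma$ perfect matching of $V$. Hence $J\sd V\in\I_\sigma$.
\item Let $|D|=k+1$, and let $u,v\in D$ be distinct, with $D-u\in\I_1$ and $D-v\in\I_2$. Then $(J\sd D)+u+v$ can be partitioned into a path of $G_J$ from $u$ to $v$ and cycles of $G_J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 holds because every arc advances by at most one position. For part 2, list the chosen arcs as $a_1\to b_1,a_2\to b_2,\dots$ in the order of the path. An arc $a_i\to b_j$ must have $j\le i$, so the matching is unique.

For part 3, use Proposition~\ref{prop:basic}(1) to take a type-1 perfect matching of $(J\sd D)\sd\{u\}$ and a type-2 perfect matching of $(J\sd D)\sd\{v\}$. If $u\in J$, it is covered only by the first matching, and otherwise only by the second. In both cases its single arc leaves it. Likewise, the single arc at $v$ enters $v$. Every other vertex of $J\sd D$ has one entering and one leaving arc.
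\end{proof}

A set $N$ is \emph{neutral for $J$} if $J\sd N$ is feasible and has size $k$. By Proposition~\ref{prop:basic}(1), such a set can be partitioned into cycles of $G_J$. By Proposition~\ref{prop:basic}(2), every induced cycle of $G_J$ (possibly of length two) is neutral for $J$, and it is then a minimal nonempty neutral set. When $J$ is not mentioned, we mean $J=I$. A set $W$ is \emph{balanced} if $|W\cap I|=|W\setminus I|$.

\section{Certifying Reachability with the Oracle}\label{sec:tests}

In this section we develop two tests. The first certifies that a set is strongly connected in $G$. The second certifies that a set carries a path, but leaves the direction of the path unknown. Both rest on the following description of small exchanges.

\begin{lemma}\label{lem:local}
Let $J$ be a feasible set of size $k$ and let $Q\subseteq J$.
\begin{enumerate}
\item Let $y\notin J$, and suppose that $J-q+y$ is infeasible for every $q\in Q$. For distinct $q,q'\in Q$, the set $J-q-q'+y$ is feasible if and only if one of $q,q'$ is an in-neighbor of $y$ in $G_J$ and the other is an out-neighbor.
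\item Suppose that each element of $Y\subseteq X\setminus J$ has exactly one in-neighbor and exactly one out-neighbor in $Q$. Then $(J\setminus Q)\cup Y$ is a feasible set of size at most $k$ if and only if these in-neighbors are distinct and these out-neighbors are distinct.
\end{enumerate}
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:basic}(3), the set in part 1 is feasible exactly when $\{q,q'\}$ contains an in-neighbor and an out-neighbor of $y$. By assumption, no element of $Q$ is both.

For part 2, suppose that $y$ and $y'$ have the same type-$\sigma$ neighbor $q$. Then $(J\setminus Q)+y+y'$ lies in the span of the smaller set $(J\setminus Q)+q$, and so contains a $\sigma$-circuit. If the type-$\sigma$ neighbors are distinct, then Proposition~\ref{prop:basic}(2) shows that replacing them by $Y$ in $J$ gives a member of $\I_\sigma$ of size $k$. This set contains $(J\setminus Q)\cup Y$.
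\end{proof}

\begin{lemma}\label{lem:cycle}
Given a feasible set $J$ of size $k$ and $R\subseteq X$, we can find the vertex set of an induced cycle of $G_J[R]$, or determine that $G_J[R]$ is acyclic, in polynomial time with $\cO(n^5)$ queries.
\end{lemma}
\begin{proof}
Cycles of length two are found by querying the sets $J-x+y$. Suppose that there are none, and apply Lemma~\ref{lem:local}(1) with $Q=R\cap J$ to each $y\in R\setminus J$. The feasible pairs $\{q,q'\}$ form a complete bipartite graph between the in-neighbors and out-neighbors of $y$. If there is no such pair, then $y$ is on no cycle and we delete it from $R$. Otherwise we learn these two sets, the \emph{sides} of $y$, but not which is which. We now know the undirected graph $\Gamma$ underlying $G_J[R]$, and we know its orientation up to one bit for each $y$.

Consider an induced path $q,y,x,y',q'$ of $\Gamma$, or an induced 4-cycle written in this way with $q=q'$. Suppose that $q,x$ lie on different sides of $y$, and that $x,q'$ lie on different sides of $y'$. By Lemma~\ref{lem:local}(2), the set $(J\setminus\{q,x,q'\})+y+y'$ is feasible if and only if exactly one of the edges $xy,xy'$ is directed into $x$. One query therefore gives the sum modulo 2 of the bits of $y$ and $y'$. Collect all these equations. They are satisfied by the true orientation. Take any solution, and let $H$ be the resulting orientation of $\Gamma$.

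An induced cycle of $\Gamma$ is directed exactly when each of its vertices outside $J$ has its two neighbors on different sides, and each of its vertices in $J$ has exactly one entering edge. These conditions have the same truth values in $H$ and in $G_J[R]$. Thus the induced directed cycles of the two graphs have the same vertex sets. In both graphs a shortest directed cycle is induced. We may therefore return a shortest cycle of $H$, or report that there is none.
\end{proof}

To \emph{peel} a set $W$, start with $N_0=\emptyset$. Given $N_{i-1}$, apply Lemma~\ref{lem:cycle} with $J=I\sd N_{i-1}$ and $R=W\setminus N_{i-1}$. If it returns a cycle $Z_i$, put $N_i=N_{i-1}\cup Z_i$ and continue. Let $N_r$ be the last set obtained. Every $N_i$ is neutral, and no neutral set lies strictly between $N_{i-1}$ and $N_i$. If $W$ is neutral, then $N_r=W$, since $W\setminus N_r$ is neutral for $I\sd N_r$ but contains no cycle. All choices are made by fixed rules, so peeling is deterministic.

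\subsection{Knots}

\begin{definition}
A nonempty neutral set $W$, peeled into $Z_1,\dots,Z_r$, is a \emph{knot} if none of the sets $W\setminus Z_i$ with $i<r$ is neutral.
\end{definition}

\begin{lemma}\label{lem:knot}
If $W$ is a knot, then $G[W]$ is strongly connected.
\end{lemma}
\begin{proof}
Suppose that $\emptyset\ne T\subsetneq W$ and that no arc goes from $T$ to $W\setminus T$. We first prove the usual block-triangular decomposition: a set $N\subseteq W$ is neutral if and only if both $N\cap T$ and $N\setminus T$ are neutral.

Under either assumption both parts are balanced, because no cycle of $G[W]$ meets both $T$ and $W\setminus T$. Fix $\sigma$. We can name the parts $N'$ and $N''$ so that there is no type-$\sigma$ arc between $N'\setminus I$ and $N''\cap I$: take $N'=N\cap T$ if $\sigma=2$, and $N'=N\setminus T$ if $\sigma=1$. Let $F=I\setminus N''$ and $F'=F\sd N'$. Then $|F'|=|F|$ and $F'\subseteq\spa_\sigma(F)$. If $F'\notin\I_\sigma$, then neither $I\sd N$ nor $I\sd N'$ is in $\I_\sigma$, since both contain $F'$. Otherwise $F'$ and $F$ have the same span. In this case $I\sd N'=F'\cup(N''\cap I)$ is in $\I_\sigma$, and $I\sd N=F'\cup(N''\setminus I)$ is in $\I_\sigma$ if and only if $I\sd N''=F\cup(N''\setminus I)$ is. This proves the decomposition.

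It follows that $N_{i-1}\cup(Z_i\cap T)=(N_i\cap T)\cup(N_{i-1}\setminus T)$ is neutral. Hence each $Z_i$ is contained in $T$ or in $W\setminus T$. Let $S$ be the one of these two sets that does not contain $Z_r$, and let $i<r$ be the largest index with $Z_i\subseteq S$. Then $W\setminus Z_i=(N_{i-1}\cap S)\cup(W\setminus S)$ is neutral, so $W$ is not a knot.
\end{proof}

\subsection{Bridges}

\begin{definition}\label{def:bridge}
Let $W$ satisfy $|I\sd W|=k+1$. Peel $W$, and put $J=I\sd N_r$ and $R=W\setminus N_r$. We call $W$ a \emph{bridge} if there are distinct $x,x'\in I\setminus W$ for which the following hold, where $Q=(R\cap J)+x+x'$.
\begin{enumerate}[label=(\alph*)]
\item For each $y\in R\setminus J$, no set $J-q+y$ with $q\in Q$ is feasible, and there is exactly one pair $\{q,q'\}\subseteq Q$ for which $J-q-q'+y$ is feasible.
\item These pairs, one for each $y$, are the edges of an undirected path on $Q$ from $x$ to $x'$.
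\item The set $(I\sd W)-x-x'$ is feasible.
\end{enumerate}
\end{definition}

Knots and bridges can both be recognized in polynomial time with $\cO(n^6)$ queries.

\begin{lemma}\label{lem:bridge}
Let $W$ be a bridge. For each $\sigma$, the set $D=I\sd W$ contains exactly one $\sigma$-circuit, namely $C_\sigma(W)=\{z\in D: D-z\in\I_\sigma\}$. Moreover:
\begin{enumerate}
\item The unordered pair $\{C_1(W),C_2(W)\}$ can be computed in polynomial time.
\item $C_1(W)\ne C_2(W')$ for every bridge $W'$.
\item If $u\in C_1(W)\setminus I$ and $v\in C_2(W)\setminus I$, then $G[W]$ contains a path from $u$ to $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (a) and Lemma~\ref{lem:local}(1), each $y\in R\setminus J$ has exactly one in-neighbor and one out-neighbor in $Q$. The set in (c) is $(J\setminus Q)\cup(R\setminus J)$, so by Lemma~\ref{lem:local}(2) the in-neighbors are distinct, as are the out-neighbors. Together with (b), this shows that $G_J[R+x+x']$ is a directed path with ends $x,x'$ and no further arcs. Name the ends so that it runs from $x$ to $x'$.

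Since $D=J\sd R$, Proposition~\ref{prop:basic}(1,2) gives $D-x\in\I_1\setminus\I_2$ and $D-x'\in\I_2\setminus\I_1$. Thus $D$ contains a unique $\sigma$-circuit for each $\sigma$, with $C_1(W)\subseteq D-x'$ and $C_2(W)\subseteq D-x$. It follows that
\[
C_1(W)=\{z\in D-x': D-x'-z\text{ is feasible}\},\qquad
C_2(W)=\{z\in D-x: D-x-z\text{ is feasible}\}.
\]
We can compute both sets without knowing which end is which, giving part 1. Part 2 holds because $C_1(W)\subseteq D-x'$ contains no 2-circuit. In part 3 we have $u,v\in D\setminus I\subseteq W$, and the claim is trivial if $u=v$ and follows from Lemma~\ref{lem:paths}(3) otherwise.
\end{proof}

We call $C_1(W)$ and $C_2(W)$ the \emph{circuits of the bridge} $W$. The next lemma supplies bridges.

\begin{lemma}\label{lem:isbridge}
Let $W$ be the set of internal vertices of a taut path in $G$ from $x\in I$ to $x'\in I-x$. Suppose that no arc goes from $W$ to $x$ and no arc goes from $x'$ to $W$. Then $W$ is a bridge. Moreover, $C_1(W)$ contains the first two vertices of the path, and $C_2(W)$ contains the last two.
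\end{lemma}
\begin{proof}
Let $D=I\sd W$. By Lemma~\ref{lem:paths}(2), deleting either of the first two vertices from $D$ gives a member of $\I_1$, and deleting either of the last two gives a member of $\I_2$. This gives condition (c), and it will give the final claim once $W$ is known to be a bridge.

Let $J$ and $R$ be as in Definition~\ref{def:bridge}. Since $G_J[R]$ is acyclic, Lemma~\ref{lem:paths}(3) gives a path of $G_J$ from $x$ to $x'$ whose internal vertices are exactly $R$. We show that $G_J[R+x+x']$ has no other arc. Conditions (a) and (b) then follow from Lemma~\ref{lem:local}(1).

Acyclicity excludes backward arcs within $R$. Since $G$ has no arc from $W$ to $x$, the set $(I\cup W)-x$ lies in $\spa_2(I-x)$, which has rank $k-1$. Hence $J-x+y\notin\I_2$ for all $y\in R\setminus J$, and $G_J$ has no arc from $R$ to $x$. In the same way it has no arc from $x'$ to $R$.

Finally, suppose that the path is not taut in $G_J$. Then a shortest path from $x$ to $x'$ in $G_J[R+x+x']$ has a set of internal vertices $R'\subsetneq R$. By Lemma~\ref{lem:paths}(2), the set $D'=J\sd R'$ satisfies $D'-x\in\I_1$ and $D'-x'\in\I_2$. By Lemma~\ref{lem:paths}(3), $G$ has a path from $x$ to $x'$ whose internal vertices lie in $I\sd D'=N_r\cup R'\subsetneq W$. This contradicts Lemma~\ref{lem:paths}(1).
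\end{proof}

\section{Representative Sets for an Augmenting Path}\label{sec:main}

\subsection{The idea of the algorithm}

We give all sets distinct weights, so that there is a unique lightest augmenting path $P$. The part of $P$ from $u$ to $v$ is then the lightest set containing a path from $u$ to $v$. Suppose that some test is passed by this part, and is passed only by sets that contain such a path. If we keep the lightest candidate that passes the test, then this part of $P$ can never be displaced once it has been found. We obtain new candidates as unions of a constant number of stored sets.

Strong connectivity, certified by knots, is such a test, since it does not depend on the directions of the arcs. However, a long strongly connected part of $P$ need not be a union of a few shorter ones. To cross it in small steps we use bridges. Here a lighter bridge might run in the wrong direction. We prevent this by letting a bridge compete only with bridges that share a specified circuit of a stored parent. By Lemma~\ref{lem:bridge}(2), all of these run the same way.

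Each level of parents multiplies the number of guesses by $\cO(n^2)$. We will show that two levels always suffice to reach the next strongly connected part of $P$. At that point the parents can be forgotten.

\subsection{The algorithm}

Number the elements $1,\dots,n$, and let $w(W)=\sum_{e\in W}(2^{n+1}+2^e)$. Distinct sets have distinct weights, and a set with fewer elements is lighter. To \emph{offer} $W$ to a table entry means to store $W$ there if the entry is empty or holds a heavier set.

\begin{definition}
A \emph{guess} over a family $\cF$ is a tuple $(A,C,u,v)$, where $A\in\cF$ is a bridge, called the \emph{parent}, $C$ is one of the two circuits of $A$, and $u,v\in X$. Let $C'$ be the other circuit of $A$. A set $W$ \emph{matches} the guess if $W$ is a bridge containing $A$, one circuit of $W$ is $C$, the other contains $v$, and $C'\cap(W\setminus A)=\{u\}$.
\end{definition}

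The procedure is shown in Algorithm~\ref{alg:main}. It never refers to $M_1$ or $M_2$ individually.

\begin{algorithm}[h]
\KwIn{a common independence oracle and a feasible set $I$ of size $k$.}
\myproc{$\Augment(I)$}{
Create an empty entry $S[u,v]$ for all $u,v\in X$, and set $S[u,u]\gets\{u\}$ for all $u$\;
\RepTimes{$n$}{
Let $\cF_0$ be the family of sets stored in $S$\;
$\cF_1\gets\Grow(\cF_0)$ and $\cF_2\gets\Grow(\cF_1)$\;
\ForEach{$W$ that is a union of two intersecting members of $\cF_0$, or is a knot and a union of at most six members of $\cF_2$}{
Offer $W$ to $S[u,v]$ for all $u,v\in W$\;
}
}
\lIf{some $W$ stored in $S$ makes $I\sd W$ feasible of size $k+1$}{\Return $I\sd W$}
\Return ``$I$ is maximum''\;
}
\myproc{$\Grow(\cF)$}{
Create an empty entry $\mathit{Rep}[\gamma]$ for each guess $\gamma$ over $\cF$\;
\RepTimes{$n$}{
Let $\cF'$ consist of $\cF$ and the sets stored in $\mathit{Rep}$\;
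\ForEach{union $W$ of at most three members of $\cF'$}{
Offer $W$ to $\mathit{Rep}[\gamma]$ for every $\gamma$ that $W$ matches\;
}
}
\Return $\cF$ together with the sets stored in $\mathit{Rep}$\;
}
\caption{Augmentation with a common independence oracle}
\label{alg:main}
\end{algorithm}

\subsection{An example with hidden arcs}

Let $I=\{x_1,\dots,x_k\}$. Let $M_2$ be the partition matroid allowing one element from each of the classes $Y_1+x_1,\dots,Y_k+x_k$ and $\{t\}$. The matroid $M_1$ is represented in a real vector space with basis $b_0,\dots,b_k$, where $x_j=b_j$ and $t=b_k$. One element $y_j\in Y_j$ is a generic combination of $b_{j-1},\dots,b_k$. The other elements of $Y_j$ are \emph{decoys}, and are generic combinations of $b_j,\dots,b_k$. The only feasible set of size $k+1$ is $\{y_1,\dots,y_k,t\}$, given by the path $y_1,x_1,y_2,x_2,\dots,y_k,x_k,t$.

Every set that avoids $t$ and is independent in $M_2$ is feasible. Thus a search starting from the source cannot tell $y_j$ from a decoy before it reaches $t$. Our algorithm succeeds from the other end. It stores the two-cycles $\{y_j,x_j\}$ and $\{x_k,t\}$, and then assembles the knots $\{x_j,y_{j+1},\dots,x_k,t\}$ for decreasing $j$. If $y_{j+1}$ is replaced by a decoy, the set is no longer neutral, because no arc goes from $x_j$ into it. In general, hidden arcs of both types occur, and the path may have to be assembled starting from many places in its interior.

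\subsection{Analysis}

Suppose that a feasible set of size $k+1$ exists, and let $P$ be the lightest path of $G$ from a source to a sink. It has the fewest vertices among such paths, so it is taut, and $I\sd P$ is feasible of size $k+1$. An \emph{interval} is a subpath of $P$. Its \emph{arcs} are those between consecutive vertices.

Exchanging the names of $M_1$ and $M_2$ reverses all arcs and exchanges their types. It also reverses $P$, but it does not affect the execution of the algorithm. This is what we mean by \emph{symmetry} below.

\begin{lemma}\label{lem:lightest}
Let $Q$ be the interval from $u$ to $v$. If $G[W]$ contains a path from $u$ to $v$, then $w(W)\ge w(Q)$. Consequently, once $Q$ is offered to $S[u,v]$, it remains stored there.
\end{lemma}
\begin{proof}
The set $(P\setminus Q)\cup W$ contains a path from a source to a sink, so $w(P)-w(Q)+w(W)\ge w(P)$. By Lemma~\ref{lem:knot} and induction, every set stored in $S[u,v]$ is strongly connected and contains $u$ and $v$. The second claim follows because weights are distinct.
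\end{proof}

The next two lemmas play the same role for $\Grow$. The first identifies a lower bound on the weight of any match, and the second gives a condition under which the intended set is a match.

\begin{lemma}\label{lem:rep}
Let $A$ be an interval that is a bridge and has both ends outside $I$. Let $U$ be an interval disjoint from $A$, with ends $u\in I$ and $v\notin I$. Suppose that one of the following holds.
\begin{enumerate}
\item $U$ runs from $u$ to $v$ and immediately follows $A$, and $C=C_1(A)$.
\item $U$ runs from $v$ to $u$ and immediately precedes $A$, and $C=C_2(A)$.
\item $U$ runs from $u$ to $v$ and lies before $A$, and $C=C_1(A)$.
\end{enumerate}
Then every set $W$ that matches $(A,C,u,v)$ satisfies $w(W)\ge w(A\cup U)$.
\end{lemma}
\begin{proof}
Case 2 is symmetric to case 1, so assume that $C=C_1(A)$. By Lemma~\ref{lem:bridge}(2), we have $C_1(W)=C$ and $v\in C_2(W)$. By Lemma~\ref{lem:paths}(2), the first vertex $a$ of $A$ lies in $C$. In case 1, Lemma~\ref{lem:bridge}(3) gives a path from $a$ to $v$ in $G[W]$, and Lemma~\ref{lem:lightest} applies.

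For case 3, let $U'=W\setminus A$, and note that $u,v\in U'$. Suppose that $w(U')<w(U)$, so that $|U'|\le|U|$. Let $T$ be the set of vertices reachable from $u$ in $G[U']$. By Lemma~\ref{lem:lightest}, $v\notin T$. An arc from $T$ to some $z\in A$ would give a path from $u$ to $z$ with at most $|U|+1$ vertices. However, the interval from $u$ to $z$ has at least $|U|+2$ vertices, since a vertex of $I$ lies between $v$ and $a$. By Lemma~\ref{lem:lightest} there is no such arc, and so no arc goes from $T$ to $W\setminus T$.

Let $D=I\sd W$. Since $D-a\in\I_1$, there is a type-1 perfect matching of $W-a$. It matches $T\cap I$ into $T\setminus I$, so $|T\setminus I|\ge|T\cap I|$. Put
\[
F=(I\setminus W)\cup(T\cap I),\qquad F'=(I\setminus W)\cup(T\setminus I).
\]
We have $F'\subseteq D-v\in\I_2$, and $F'\subseteq\spa_2(F)$ by Proposition~\ref{prop:basic}(3). Proposition~\ref{prop:basic}(4) now gives $u\in F\subseteq\spa_2(F')$. As $u\notin F'$, the set $F'+u$ contains a 2-circuit.

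On the other hand, $C_2(A)\subseteq I\sd A$ meets $U'$ only in $u$, so $C_2(A)\subseteq D-v+u$. This circuit contains an element of $A\setminus I$, and is therefore not contained in $F'+u$. Thus adding $u$ to the independent set $D-v$ creates two different 2-circuits, which is impossible.
\end{proof}

\begin{lemma}\label{lem:match}
Let $A$ and $A\cup U$ be bridges with $A\cap U=\emptyset$, and let $\{\sigma,\tau\}=\{1,2\}$. Let $u\in U\cap C_\tau(A)$ and $v\in C_\tau(A\cup U)$. Suppose that every arc between $A$ and $U\cap I$ has type $\tau$ and is incident with $u$. Then $A\cup U$ matches $(A,C_\sigma(A),u,v)$.
\end{lemma}
\begin{proof}
The circuits of $A$ lie in $I\sd A$, so they avoid $U\setminus I$. By Proposition~\ref{prop:basic}(1), a vertex of $U\cap I$ can belong to $C_\rho(A)$ only if there is a type-$\rho$ arc between it and $A$. Hence $C_\tau(A)\cap U=\{u\}$ and $C_\sigma(A)\cap U=\emptyset$. The latter gives $C_\sigma(A)\subseteq I\sd(A\cup U)$, so $C_\sigma(A)=C_\sigma(A\cup U)$ by uniqueness.
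\end{proof}

We now describe the intervals that the algorithm is certain to find. An interval is \emph{closed} if $G$ has an arc from its last vertex to its first, called its \emph{closing arc}. The \emph{odd arcs} of a closed interval are those of its arcs whose type differs from that of the closing arc.

\begin{definition}\label{def:solid}
By recursion on length, an interval $Z$ is \emph{solid} if one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $Z$ is a single vertex.
\item $Z$ is the union of two intersecting solid intervals, both shorter than $Z$.
\item $Z$ is closed, and some odd arc of $Z$ lies in no solid interval properly contained in $Z$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:solid}
\leavevmode
\begin{enumerate}
\item Every odd arc of a closed interval $Z$ lies in a solid interval contained in $Z$.
\item If every arc of an interval $Q$ lies in a solid interval contained in $Q$, then $Q$ is solid.
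\item $P$ is solid.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 is immediate from (iii). For part 2, take the longest solid prefix of $Q$. If it is not $Q$, its union with a solid interval containing the next arc is a longer solid prefix.

For part 3, we may assume that $P$ has more than one vertex. Let it run from the source $s$ to the sink $t$. For every $x\in I$, the graph $G$ has the arcs $x\to s$ and $t\to x$. Thus $P-t$ is closed, and its odd arcs are all the type-2 arcs of $P$. Likewise $P-s$ is closed, and its odd arcs are all the type-1 arcs of $P$. Now apply parts 1 and 2.
\end{proof}

The following lemma is the main step. A \emph{round} is one iteration of the outer loop of $\Augment$.

\begin{lemma}\label{lem:round}
Let $Z$ satisfy Definition~\ref{def:solid}(iii). Consider a round in which $\cF_0$ contains every solid interval properly contained in $Z$. Then $Z$ is a knot, and it is a union of at most six members of $\cF_2$.
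\end{lemma}
\begin{proof}
Let $Z$ run from $z$ to $z'$. By symmetry, we may assume that $z\in I$. Then the closing arc $z'\to z$ has type 2, and the odd arcs have type 1.

Call an arc of $Z$ a \emph{gap} if it lies in no solid interval properly contained in $Z$. Let $e_1,\dots,e_m$ be the gaps in order. Deleting them splits $Z$ into intervals $B_0,\dots,B_m$, where $e_i$ leads from $B_{i-1}$ to $B_i$. Each $B_i$ is solid by Lemma~\ref{lem:solid}(2), so $B_i\in\cF_0\subseteq\cF_1\subseteq\cF_2$. By assumption some gap has type 1; let $e_f$ be the first one.

A backward arc is the closing arc of the interval between its ends. Lemma~\ref{lem:solid}(1) therefore gives two rules for backward arcs with both ends in $Z$.
\begin{enumerate}[label=(G\arabic*)]
\item The only backward arc of type 2 that jumps over a gap of type 1 is $z'\to z$.
\item No backward arc of type 1 jumps over a gap of type 2.
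\end{enumerate}

\medskip\noindent\emph{Step 1: $Z$ is a knot.}
Let $H=B_f\cup\dots\cup B_m$. Both ends of $H$ are outside $I$, so $H$ is not balanced. By (G1) and tautness, the only type-2 arc between $H$ and $Z\setminus H$ is $z'\to z$. Every type-2 perfect matching of $Z$ must therefore use this arc. By Lemma~\ref{lem:paths}(2), $Z-z-z'$ has a unique type-2 perfect matching, and $Z$ has a unique type-1 perfect matching. Hence $Z$ is neutral.

Let $N\subsetneq Z$ be neutral, and partition it into cycles. By Lemma~\ref{lem:paths}(1), none of them uses $z'\to z$. Their type-2 arcs then match $N\cap H$ within itself, so $N\cap H$ is balanced. Now peel $Z$. For $i<r$, both $N_{i-1}$ and $N_i$ are proper neutral subsets, so $Z_i\cap H$ is balanced. Thus $(Z\setminus Z_i)\cap H$ is not balanced, and the proper subset $Z\setminus Z_i$ cannot be neutral.

\medskip\noindent\emph{Step 2: bridges between gaps.}
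Let $e_{m+1}$ denote the closing arc. For $1\le i<j\le m+1$ with $e_i$ of type 1 and $e_j$ of type 2, put
\[
W_{i,j}=B_i\cup\dots\cup B_{j-1}.
\]
Both ends of this interval are outside $I$. Call it \emph{admissible} if $(i,j)\ne(1,m+1)$. We claim that Lemma~\ref{lem:isbridge} applies to each admissible $W_{i,j}$, with $x$ the tail of $e_i$ and $x'$ the head of $e_j$.

An arc from $W_{i,j}$ to $x$ would have type 2 and jump over $e_i$. By (G1) it would be $z'\to z$, which forces $(i,j)=(1,m+1)$. So there is none. If $j\le m$, then $x,W_{i,j},x'$ is an interval and hence taut, and (G2) excludes arcs from $x'$ to $W_{i,j}$. If $j=m+1$, then $x'=z$ and $i\ge2$. By (G1), the only arc from $W_{i,j}$ to $z$ starts at $z'$, so the path $x,W_{i,j},z$ is taut. There is no arc from $z$ to $W_{i,j}$, because $P$ is taut and $x$ lies between them. This proves the claim.

\medskip\noindent\emph{Step 3: the first call to $\Grow$.}
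Call $W_{i,j}$ \emph{rising} if $e_i,\dots,e_{j-1}$ all have type 1, and \emph{rooted} if $e_{i+1}$ has type 2. If $j=i+1$, then $W_{i,j}=B_i\in\cF_0$. If $j>i+1$, then
\begin{align}
W_{i,j}&=B_i\cup W_{i+1,j} &&\text{if $W_{i,j}$ is rising},\label{eq:rise}\\
W_{i,j}&=W_{i,h}\cup B_h\cup W_{h+1,j} &&\text{if $W_{i,j}$ is rooted}.\label{eq:root}
\end{align}
Here $h$ is the largest index below $j$ for which $e_h$ has type 2, and the last term is omitted when $h+1=j$. Each set $W_{\cdot,\cdot}$ on the right is admissible, is rising or rooted, and has a smaller difference of indices. This holds even if $W_{i,j}$ itself is not admissible.

We show by induction on $j-i$ that every admissible rising or rooted $W_{i,j}$ with $j>i+1$ is stored permanently after $j-i-1$ iterations of $\Grow(\cF_0)$. By \eqref{eq:rise} and \eqref{eq:root}, it is among the unions formed in that iteration. It remains to give a guess for which it is the lightest match. In both cases below, the required memberships in circuits come from Lemma~\ref{lem:isbridge}.

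If $W_{i,j}$ is rooted, take the parent $A=B_i=W_{i,i+1}$, which is admissible, and let $U=W_{i,j}\setminus A$. Let $u$ and $v$ be the first and last vertices of $U$. By (G2) and tautness, the only arc between $A$ and $U\cap I$ is $e_{i+1}$. Lemmas~\ref{lem:match} and~\ref{lem:rep}(1) show that $W_{i,j}$ is the lightest match for $(A,C_1(A),u,v)$.

If $W_{i,j}$ is rising, take the parent $A=B_{j-1}=W_{j-1,j}$, which is admissible, and let $U=W_{i,j}\setminus A$. Let $u$ and $v$ be the last and first vertices of $U$. Since $z\notin U$, (G1) and tautness show that the only arc between $A$ and $U\cap I$ is $e_{j-1}$. Lemmas~\ref{lem:match} and~\ref{lem:rep}(2) show that $W_{i,j}$ is the lightest match for $(A,C_2(A),u,v)$.

Thus $\cF_1$ contains all admissible rising or rooted intervals. Let $p\ge f$ be the smallest index for which $e_{p+1}$ has type 2. Then $W_{f,p+1}$ is rising, $W_{p,m+1}$ is rooted, and their union is $H$. If $f=1$, then by \eqref{eq:rise} and \eqref{eq:root} the set $Z=B_0\cup H$ is a union of at most $1+2+3$ members of $\cF_1$, and we are done.

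\medskip\noindent\emph{Step 4: the second call to $\Grow$.}
Suppose that $f\ge2$. Then $W_{f,p+1}$ and $A=W_{p,m+1}$ are admissible, so both belong to $\cF_1$. We recover the beginning of $Z$ by extending the parent $A$ through the closing arc. For $0\le j\le f-2$, let $U_j=B_0\cup\dots\cup B_{j-1}$, with $U_0=\emptyset$.

Fix $1\le j\le f-2$, so that $e_j$ has type 2. Let $x\in B_{p-1}$ be the tail of $e_p$, and let $x'\in B_j$ be the head of $e_j$. Since $j<p-1$, the order along $P$ is $U_j,x',x,A$, with $x'\ne x$. Consider the path
\[
x,\ A,\ U_j,\ x',
\]
which passes from $A$ to $U_j$ by the closing arc. An arc from $A+x$ to $U_j+x'$ jumps over $e_p$ if it has type 2, and over $e_j$ if it has type 1. By (G1) and (G2), it must be the closing arc. As $A+x$ and $U_j+x'$ are intervals, the displayed path is taut. No arc enters $x$ from $A$, by (G1), or from $U_j$, by tautness of $P$. No arc goes from $x'$ to $U_j$, by (G2), or to $A$, by tautness of $P$. By Lemma~\ref{lem:isbridge}, $A\cup U_j$ is a bridge, and $C_2(A\cup U_j)$ contains the last vertex $v$ of $U_j$.

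By Step 2 we have $z\in C_2(A)$. The only arc between $A$ and $U_j\cap I$ is the closing arc. Lemmas~\ref{lem:match} and~\ref{lem:rep}(3) show that $A\cup U_j$ is the lightest match for the guess $(A,C_1(A),z,v)$ over $\cF_1$. Since $A\cup U_j=(A\cup U_{j-1})\cup B_{j-1}$, it is stored permanently after $j$ iterations of $\Grow(\cF_1)$. Therefore
\[
Z=(A\cup U_{f-2})\cup B_{f-2}\cup B_{f-1}\cup W_{f,p+1}
\]
is a union of four members of $\cF_2$.
\end{proof}

Our main result now follows.

\begin{theorem}\label{thm:main}
Let $M_1$ and $M_2$ be arbitrary matroids on a ground set of $n$ elements. Given only a common independence oracle, a common independent set of maximum cardinality can be found deterministically in time polynomial in $n$.
\end{theorem}
\begin{proof}
Start with $I=\emptyset$ and call $\Augment$ until it reports that $I$ is maximum. Every returned set has been checked to be feasible and larger than $I$, so there are at most $n+1$ calls. We must show that a call succeeds whenever a feasible set of size $|I|+1$ exists.

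We claim that a solid interval $Z$ from $u$ to $v$ is stored in $S[u,v]$ after $|Z|-1$ rounds and at all later times. Single vertices are stored initially. For a longer interval, induction shows that all shorter solid intervals belong to $\cF_0$ in round $|Z|-1$. The interval $Z$ is then offered to $S[u,v]$ in this round: this is immediate in case (ii) of Definition~\ref{def:solid}, and follows from Lemma~\ref{lem:round} in case (iii). By Lemma~\ref{lem:lightest}, it stays there. Since $P$ is solid by Lemma~\ref{lem:solid}(3), it is stored after the last round, and the call succeeds.

For the running time, note that $|\cF_0|\le n^2$ and that there are at most $2n^2|\cF|$ guesses over a family $\cF$. Hence $|\cF_1|=\cO(n^4)$ and $|\cF_2|=\cO(n^6)$. A round therefore forms $\cO(n^{36})$ unions. Testing whether a union is a knot or a bridge, and computing its circuits in the latter case, takes polynomial time and $\cO(n^6)$ queries. The weights have $\cO(n)$ bits. There are $\cO(n^2)$ rounds over all calls, so the algorithm makes $\cO(n^{44})$ queries and runs in polynomial time.
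\end{proof}

\end{document}
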